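\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Embedding of real analytic Banach manifolds]{The Morrey--Grauert theorem for manifolds modelled on Banach spaces with the bounded approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $X$ be a separable Banach space with the bounded approximation property, for instance $c_0$, $\ell_1$, $L_1[0,1]$ or $C[0,1]$. We prove that every separable real analytic manifold $M$ modelled on $X$ embeds analytically as a closed split submanifold of a Banach space, and that the sheaf of analytic sections of every Banach vector bundle over $M$ is acyclic. No smoothness, convexity or unconditionality is required of $X$. It follows that analytic maps extend from closed split submanifolds of $M$, and that de Rham's theorem holds on $M$ for analytic forms.
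\end{abstract}

\maketitle

\section{Introduction and main results}

This paper deals with the existence of global real analytic functions on an abstract infinite-dimensional manifold. Specifically, if $M$ is a separable real analytic manifold modelled on a Banach space $X$, is $M$ analytically diffeomorphic to a closed submanifold of a Banach space? For smooth manifolds one obtains an embedding by multiplying the charts by cut-off functions. Such functions are never analytic, and on spaces such as $\ell_1$, $L_1[0,1]$ or $C[0,1]$ they do not exist even in the class $\mathcal C^1$ \cite{DGZ}. For these models it is not clear that $M$ carries any non-constant differentiable function.

In finite dimensions, H. Cartan \cite{Cartan} proved Theorems A and B for real analytic submanifolds of $\R^n$. The embedding problem was then solved by C. B. Morrey \cite{Morrey} for compact manifolds and by H. Grauert \cite{Grauert} in general. In infinite dimensions, the counterpart of the first of these two steps rests on the complex theory of L. Lempert and I. Patyi \cite{Lempert,LP}. S. Simon \cite{Simon} proved that real analytic Banach vector bundles are acyclic over open subsets of a space with an unconditional basis. Patyi and Simon \cite{PS}, in the work closest to ours, extended this to closed split submanifolds of such open sets. Later, Patyi \cite{Patyi2} showed that a Schauder basis suffices for most of the complex theory. All these results concern manifolds that already lie in a Banach space. Patyi and Simon point out in \cite[\S5]{PS} that the analogue of Grauert's theorem seems to be unknown even for Hilbert manifolds.

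Our purpose is to carry out the second step for every separable model space with the bounded approximation property. Grauert's proof uses a strictly plurisubharmonic exhaustion and the compactness of restriction operators, and neither is at our disposal. We introduce instead an approximation property for finite unions of small balls. It holds in charts, and an alternating iteration shows that it passes from two open sets to their union.

Several ingredients are borrowed. The reduction to finite dimensions by finite rank operators goes back to L. Gruman and C. O. Kiselman \cite{GK}. The auxiliary variable which measures the distance to the range of the operator appears in Lempert's work \cite{Lempert,Lempert2}. The iteration is of the type of Schwarz's alternating method and Cartan's splitting lemma, and the passage from finite unions to the whole manifold is E. Michael's \cite{Michael}.

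\smallskip
Let us fix the notation. Banach spaces are real unless otherwise stated. The complexification $X_\CC$ has the norm $\|z\|=\sup\{|\varphi(z)|:\varphi\in X^*,\ \|\varphi\|\le1\}$. With this norm, $\Re$ and $\Im$ are contractions, operators keep their norms, and complexification commutes with $\ell_\infty$-sums. We write $D(x,r)$ for the open ball of $X_\CC$ with center $x\in X$ and radius $r$. A map is \emph{analytic} if it is locally the restriction of a holomorphic map. By the Cauchy estimates, a locally uniformly bounded family of holomorphic maps is holomorphic as a map into the $\ell_\infty$-sum of the targets. We use this without further comment.

Manifolds are Hausdorff and paracompact, hence metrizable. A submanifold is \emph{split} if it corresponds, in suitable charts, to a complemented subspace. The transition functions of an analytic Banach vector bundle $E$ are analytic for the operator norm, and $\A^E$ denotes the sheaf of analytic sections of $E$. We use the hypothesis on the model space in the following standard form.

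\begin{defn}
A Banach space $X$ has the bounded approximation property (BAP) if there is $\lambda\ge1$ such that every finite subset of $X$ is fixed pointwise by a finite rank operator $T:X\to X$ with $\|T\|\le\lambda$.
\end{defn}

Every space with a Schauder basis has the BAP. The property passes to complemented subspaces, to finite products and from $X$ to $c_0(X)$. Our main results are the following.

\begin{thm}\label{embedding}
Let $X$ be a separable Banach space with the BAP and let $M$ be a separable analytic manifold modelled on $X$. Then $M$ is analytically diffeomorphic to a closed split analytic submanifold of $c_0(X)\times C[0,1]$.

Furthermore, this submanifold is an analytic retract of an open neighborhood.
\end{thm}

\begin{thm}\label{vanishing}
Let $M$ be as in Theorem \ref{embedding} and let $E$ be an analytic Banach vector bundle over $M$, with arbitrary fibers. Then $H^q(M,\A^E)=0$ for all $q\ge1$.
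\end{thm}

\begin{cor}\label{extension}
Let $M$ be as in Theorem \ref{embedding}, let $N$ be a closed split analytic submanifold of $M$ and let $Z$ be a Banach space. Then every analytic map $f:N\to Z$ is the restriction of an analytic map $M\to Z$.
\end{cor}

The word ``split'' cannot be omitted here, even for linear subspaces (see \cite{AB}). Finally, as observed in \cite[\S5]{PS}, the conclusion of Theorem \ref{vanishing} yields a de Rham theorem, for which no partitions of unity are needed.

\begin{cor}\label{derham}
For $M$ as in Theorem \ref{embedding}, the complex of analytic differential forms on $M$ computes the cohomology $H^*(M,\R)$.
\end{cor}

These results apply, in particular, to every separable Banach--Lie group whose Lie algebra has the BAP. The BAP enters only through Lemma \ref{linear}, and we do not know whether it can be removed. In the Appendix we show that for Hilbert manifolds the target in Theorem \ref{embedding} can be taken to be a Hilbert space.

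\section{The proofs}

We prove Theorem \ref{vanishing} first. We take for granted two classical facts about holomorphic maps of finitely many variables with values in a complex Banach space (see \cite{Bungart}). The additive Cousin problem is solvable for every open cover of a pseudoconvex open subset of $\CC^n$. A map which is holomorphic near a polynomially convex compact set is a uniform limit of polynomials on that set. We need them in the following form.

\begin{lem}\label{finite}
Let $K\subset\CC^n$ be compact and polynomially convex, and let $D_1,\dots,D_m$ be open sets covering $K$. There is a constant $C$ with this property. If $H$ is a complex Banach space, $\eps>0$, and $\Phi_j:D_j\to H$ are holomorphic with $\|\Phi_j-\Phi_k\|\le\eps$ on $D_j\cap D_k$, then there is a polynomial $\Pi:\CC^n\to H$ with $\|\Pi-\Phi_j\|\le C\eps$ on $K\cap D_j$ for every $j$.
\end{lem}

\begin{proof}
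Otherwise, for every $l\in\mathbb N$ there are data $\Phi^l_j:D_j\to H_l$, with $\eps=1$, for which the constant $l$ fails. The maps $c_{jk}=(\Phi^l_j-\Phi^l_k)_l$ form a holomorphic cocycle with values in the unit ball of $(\bigoplus_l H_l)_\infty$. Choose a pseudoconvex open set $\Omega$ with $K\subset\Omega\subset\bigcup_j D_j$, and write $c_{jk}=h_j-h_k$ with $h_j=(h^l_j)_l$ holomorphic on $\Omega\cap D_j$.

Near each point of $K$ some $h_k$ is bounded, and $\|h_j-h_k\|\le1$. Hence there is $C_0$ with $\|h_j\|\le C_0$ on $K\cap D_j$ for all $j$. For fixed $l$, the maps $\Phi^l_j-h^l_j$ define a single holomorphic map on $\Omega$, and we approximate it within $1$ on $K$ by a polynomial. Thus the constant $C_0+1$ works for every $l$, a contradiction.
\end{proof}

The following quadratic polynomials serve as a substitute for the square of the distance. Let $X$ be any separable Banach space and let $(x_n)_{n\ge1}$ be dense in $X$. For $\xi\in X$ choose $\varphi_{\xi,n}\in X^*$ of norm at most $1$ with $\varphi_{\xi,n}(x_n-\xi)=\|x_n-\xi\|$. For $z\in X_\CC$, $x\in X$ and $r>0$ put
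\[
Q_\xi(z)=\sum_{n\ge1}4^{-n}\varphi_{\xi,n}(z-\xi)^2,\qquad
\omega(x,r)=\sup_{n\ge1}2^{-n}\bigl(r-2\|x-x_n\|\bigr).
\]
The function $\omega$ is continuous and nondecreasing in $r$, and $0<\omega(x,r)\le r/2$. Clearly
\begin{equation}\label{Q1}
|Q_\xi(z)|\le\|z-\xi\|^2,\qquad \Re Q_\xi(z)\ge Q_\xi(\Re z)-\|\Im z\|^2.
\end{equation}
If $\|x-\xi\|\ge r$, then $\varphi_{\xi,n}(x-\xi)\ge r-2\|x-x_n\|$ for all $n$, so $Q_\xi(x)\ge\omega(x,r)^2$. Since $\sqrt{Q_\xi}$ is $1$-Lipschitz on $X$, we get from \eqref{Q1} that
\begin{equation}\label{Q2}
\Re Q_\xi(z)\ge\tfrac13\omega(x,r)^2\quad\text{if }\ \|x-\xi\|\ge r\ \text{ and }\ \|z-x\|\le\tfrac13\omega(x,r).
\end{equation}
This bound depends on $x$, but it is uniform in $\xi$.

\begin{lem}\label{hull}
Let $S$ be a finite subset of a finite-dimensional subspace $G$ of $X$. Let $r_x>0$ and $s_x=\frac13\omega(x,r_x/2)$ for $x\in S$. Then the polynomial hull in $G_\CC$ of
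$L=G_\CC\cap\bigcup_{x\in S}\overline{D(x,s_x)}$ is contained in $\bigcup_{x\in S}D(x,r_x)$.
\end{lem}

\begin{proof}
Let $z=\xi+i\eta\in G_\CC$ lie in none of the balls $D(x,r_x)$. Choose $\varphi\in X^*$ with $\|\varphi\|\le1$ and $\varphi(\eta)=\|\eta\|$, and put $p(w)=Q_\xi(w)+\varphi(w-\xi)^2$. Then $\Re p(z)\le-\|\eta\|^2$.

Let $x\in S$ and $\|w-x\|\le s_x$. If $\|x-\xi\|\ge r_x/2$, then \eqref{Q2} gives $\Re p(w)\ge3s_x^2-s_x^2>0$. Otherwise $\|\eta\|>r_x/2\ge6s_x$, and \eqref{Q1} gives $\Re p(w)\ge-2s_x^2>-\|\eta\|^2$. Hence $|e^{-p(z)}|>\max_L|e^{-p}|$, and $z$ is not in the hull of $L$.
\end{proof}

A \emph{gauge} on a metric space $U$ is a function $\rho:U\to(0,1]$ which is locally bounded away from zero. A \emph{shrinking function} on $U$ is a function $\kappa:U\times(0,1]\to(0,1]$ such that $\kappa(x,r)\le r$, each $\kappa(x,\cdot)$ is nondecreasing, and each $\kappa(\cdot,r)$ is a gauge. In this case $x\mapsto\kappa(x,\rho(x))$ is a gauge, denoted by $\kappa(\cdot,\rho)$. Minima of shrinking functions, their compositions in the second variable, and $\min\{\kappa(x,r),\rho(x)\}$ are again shrinking functions.

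\begin{lem}\label{linear}
Let $X$ be a separable Banach space with the BAP. There is a shrinking function $\kappa_0$ on $X$ such that, for every finite set $S\subset X$ and all radii $r_x\in(0,1]$, there is a constant $C$ with this property. If $Y$ is a complex Banach space, $\eps>0$, and $f_x:D(x,r_x)\to Y$, $x\in S$, are bounded holomorphic maps which differ by at most $\eps$ on the overlaps, then there is a continuous polynomial $p:X_\CC\to Y$ with
\[
\|p-f_x\|\le C\eps\quad\text{on } D(x,\kappa_0(x,r_x)),\quad\text{for every }x\in S.
\]
\end{lem}

\begin{proof}
Let $\omega$ be the function associated with the space $X\oplus_\infty\R$, and define
\[
s(x,r)=\tfrac13\omega((x,0),r/4),\qquad \kappa_0(x,r)=\frac{s(x,r)}{1+\lambda}.
\]
Given $S$ and $(r_x)$, put $s_x=s(x,r_x)$. Choose a finite rank operator $T$ with $\|T\|\le\lambda$ which fixes $S$, and let $G$ be its range. In $G_\CC\times\CC$ consider the sets
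\[
D_x=\{(t,\zeta):\|t-x\|<r_x/2,\ |\zeta|<r_x/2\},\quad
L_x=\{(t,\zeta):\|t-x\|\le s_x,\ |\zeta|\le s_x\}.
\]
By Lemma \ref{hull}, the sets $D_x$ cover the polynomial hull $K$ of $\bigcup_x L_x$. Let $C$ be the constant given by Lemma \ref{finite}.

Let $H$ be the Banach space of bounded holomorphic maps from the ball $D(0,1)\subset X_\CC$ into $Y$. Define $\Phi_x:D_x\to H$ by
\[
\Phi_x(t,\zeta)(v)=f_x(t+\zeta v).
\]
These maps are holomorphic and differ by at most $\eps$ on the overlaps. So there is a polynomial $\Pi(t,\zeta)=\sum_k\Pi_k(t)\zeta^k$, with values in $H$, such that $\|\Pi-\Phi_x\|\le C\eps$ on $L_x$. In particular, for $t\in G_\CC$ with $\|t-x\|\le s_x$, for $\|v\|<1$ and for $\theta\in\R$,
\begin{equation}\label{average}
\|\Pi(t,s_xe^{i\theta})(e^{-i\theta}v)-f_x(t+s_xv)\|\le C\eps.
\end{equation}
Denote by $[h]_k$ the $k$-homogeneous Taylor term at $0$ of $h\in H$. Then $\tilde p(t,w)=\sum_k[\Pi_k(t)]_k(w)$ is a continuous polynomial on $G_\CC\times X_\CC$. Averaging \eqref{average} over $\theta$, we obtain
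\[
\|\tilde p(t,w)-f_x(t+w)\|\le C\eps\qquad(\|t-x\|\le s_x,\ \|w\|<s_x).
\]
If $\|z-x\|<s_x/(1+\lambda)$, then $\|Tz-x\|\le s_x$ and $\|z-Tz\|<s_x$, because $Tx=x$. Therefore $p(z)=\tilde p(Tz,z-Tz)$ has the required property.
\end{proof}

The constant $C$ depends on the whole set $S$, and we have no control over it. What matters is that the radius $\kappa_0(x,r_x)$ does not depend on the other points or on their radii.

\medskip
Now let $M$ and $E$ be as in Theorem \ref{vanishing}. Fix a metric $d$ on $M$, with open balls $B(x,r)$. Fix a countable, locally finite atlas $(U_i,\psi_i)$ such that each $\psi_i(U_i)$ is bounded and $E$ is trivialized over each $U_i$. Choose closed subsets $F_i$ of $M$, with $F_i\subset U_i$, whose interiors cover $M$. For $y\in M$ choose $i(y)$ with $y\in F_{i(y)}$.

For a set $I$, let $E^I$ be the bundle with fibers $\ell_\infty(I,E_y)$ and with the trivializations induced by those of $E$. A \emph{section} will mean an analytic section of some $E^I$. No gauge, shrinking function or constant below depends on $I$.

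Let $f$ be a section defined near $y\in U_i$, and read it in the $i$-th chart and trivialization. We denote by $|f|^i_{y,r}$ the supremum norm of the holomorphic extension of its germ to $D(\psi_i(y),r)$. The value is $\infty$ if there is no such extension. Put $|f|_{y,r}=|f|^{i(y)}_{y,r}$, and
\[
\|f\|_{x,r}=\sup_{y\in B(x,r)}|f|_{y,r},\qquad \|f\|_{S,\rho}=\max_{x\in S}\|f\|_{x,\rho(x)}
\]
for a finite set $S$ and a gauge $\rho$. We agree that $\|f\|_{x,r}=\infty$ if $f$ is not defined on all of $B(x,r)$, and that $\|f\|_{\emptyset,\rho}=0$. These quantities are subadditive in $f$ and nondecreasing in the radius. They have the following properties.

\begin{enumerate}
\item[(N.1)] Each $x_0\in U_i$ has an open neighborhood $V\subset U_i$ for which there is $\Lambda\ge1$ with
\[
|f|^i_{y,r/\Lambda}\le\Lambda|f|_{y,r},\qquad |f|_{y,r/\Lambda}\le\Lambda|f|^i_{y,r}\qquad(y\in V,\ r\le1).
\]
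Indeed, near $x_0$ the index $i(y)$ is one of the finitely many $j$ with $x_0\in F_j$. The corresponding changes of charts and trivializations are holomorphic, bounded and Lipschitz on complex balls around the images of $x_0$.
\item[(N.2)] For every section $f$ over an open set $U$ there is a gauge $\rho$ on $U$ with $\|f\|_{x,\rho(x)}<\infty$ for all $x\in U$. This follows from (N.1).
\item[(N.3)] If $\sum_n\|f_n\|_{x,r}<\infty$, then $\sum_nf_n$ is a section over $B(x,r)$, and $\|\sum_n f_n\|_{x,r}\le\sum_n\|f_n\|_{x,r}$. Indeed, the holomorphic extensions at each $y\in B(x,r)$ form a uniformly convergent series.
\end{enumerate}

For a gauge $R$ on an open set $U$, let $\A_R(U)$ be the class of sections $g$ over $U$ with $\|g\|_{x,R(x)}<\infty$ for every $x\in U$. Given a finite set $S$ and radii $r_x\in(0,1]$, an \emph{$\eps$-patch} is a family $(f_x)_{x\in S}$ of sections of the same $E^I$ such that $\|f_x\|_{x,r_x}<\infty$ and
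\[
|f_x-f_{x'}|_{y,\min\{r_x,r_{x'}\}}\le\eps\qquad\text{for all } y\in B(x,r_x)\cap B(x',r_{x'}).
\]
It remains an $\eps$-patch if points are deleted or radii are decreased.

\begin{defn}
An open set $U\subset M$ has property $(P)$ if there are a gauge $R$ on $U$, with $B(x,R(x))\subset U$, and a shrinking function $\kappa$ on $U$ such that the following holds. For every finite set $S\subset U$ and all radii $(r_x)$ there is a constant $C\ge1$ such that, for every $\eps>0$ and every $\eps$-patch $(f_x)$, there is $g\in\A_R(U)$ with
\[
\|g-f_x\|_{x,\kappa(x,r_x)}\le C\eps\qquad(x\in S).
\]
\end{defn}

Both $R$ and $\kappa$ may be decreased. Hence $(P)$ passes to open subsets. It clearly passes to disjoint unions of open sets as well.

\begin{lem}\label{local}
Every point of $M$ has an open neighborhood with property $(P)$.
\end{lem}

\begin{proof}
Take $V$ and $\Lambda$ as in (N.1), and write $\psi=\psi_i$. For $x\in V$, let $t(x,r)$ be the largest $t\le r$ with $X\cap D(\psi(x),t)\subset\psi(V\cap B(x,r))$. Let $t'(x,r)$ be the largest $t\le r$ such that $B(x,t)\subset V$ and $\psi(B(x,t))\subset D(\psi(x),r)$. Since $\psi$ is a homeomorphism onto an open set, $t$ and $t'$ are shrinking functions.

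Let $(f_x)$ be an $\eps$-patch with $S\subset V$, and put $t_x=t(x,r_x)/\Lambda$. By (N.1), each $f_x$ has a bounded holomorphic extension to $D(\psi(x),t_x)$. Suppose that $z$ belongs to the balls corresponding to $x$ and $x'$. Then $\Re z=\psi(y)$ for some $y\in V\cap B(x,r_x)\cap B(x',r_{x'})$, and $\|z-\psi(y)\|<\min\{r_x,r_{x'}\}/\Lambda$. By (N.1) and the identity theorem, applied on the convex intersection of the three balls involved, the two extensions differ at $z$ by at most $\Lambda\eps$.

Lemma \ref{linear} gives a polynomial $p$ with $\|p-f_x\|\le C\Lambda\eps$ on $D(\psi(x),k_x)$, where $k_x=\kappa_0(\psi(x),t_x)$. Replacing $p(z)$ by $\frac12(p(z)+\overline{p(\bar z)})$, we may assume that $p$ is real on $X$. It then defines a section $g$ over $V$. If $y\in V$ and $\|\psi(y)-\psi(x)\|<k_x/2$, then $|g-f_x|_{y,k_x/(2\Lambda)}\le C\Lambda^2\eps$ by (N.1). Since $p$ is bounded on bounded sets, $(P)$ holds with
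\[
R(x)=t'(x,1/\Lambda),\qquad \kappa(x,r)=t'\Bigl(x,\frac{\kappa_0(\psi(x),t(x,r)/\Lambda)}{2\Lambda}\Bigr).\qedhere
\]
\end{proof}

The bundles $E^I$ were introduced in order to obtain the following approximation with bounds.

\begin{lem}\label{runge}
Let $U$ have property $(P)$ with $R$ and $\kappa$. Let $S'\subset S\subset U$ be finite sets, let $r_x\in(0,1]$ for $x\in S'$, and let $\eta>0$. There is a constant $C$ such that, for every section $h$ with $\|h\|_{x,r_x}\le1$ for all $x\in S'$, there is $g\in\A_R(U)$ with
\[
\|g-h\|_{x,\kappa(x,r_x)}\le\eta\quad(x\in S'),\qquad \|g\|_{S,R}\le C.
\]
\end{lem}

\begin{proof}
Let $I_0$ be the set of all analytic sections $h$ of $E$ over $\bigcup_{x\in S'}B(x,r_x)$ which satisfy the hypothesis. Together they form one section $\mathbf h$ of $E^{I_0}$, and the family $f_x=\mathbf h$ is an $\eps$-patch for every $\eps>0$. By $(P)$ there is $\mathbf g=(g_h)_{h\in I_0}\in\A_R(U)$ with $\|\mathbf g-\mathbf h\|_{x,\kappa(x,r_x)}\le\eta$ for $x\in S'$. Put $C=\|\mathbf g\|_{S,R}$. For a section $h=(h_\iota)_{\iota\in I}$ of $E^I$ as in the statement, take $g=(g_{h_\iota})_{\iota\in I}$.
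\end{proof}

We come to the central step. Let $A^-$ and $A^+$ be open sets with property $(P)$, with gauges $R^\pm$ and shrinking functions $\kappa^\pm$. Put $U=A^-\cup A^+$ and $\mathcal G^\pm=\A_{R^\pm}(A^\pm)$. Choose a continuous function $u:U\to[-4,4]$ with $u=-4$ off $A^+$ and $u=4$ off $A^-$, and put
\[
\Sigma=\{|u|\le2\},\qquad\Sigma^-=\{-2\le u\le-1\},\qquad\Sigma^+=\{1\le u\le2\}.
\]
The sets $\{u\le3\}\subset A^-$ and $\{u\ge-3\}\subset A^+$ are closed in $U$. So we can choose a gauge $R$ and a shrinking function $\kappa$ on $U$, with $\kappa(x,r)\le R(x)$, such that:
\begin{enumerate}
\item[(a)] $R\le R^-$ and $\kappa\le\kappa^-$ on $\{u\le3\}$, while $R\le R^+$ and $\kappa\le\kappa^+$ on $\{u\ge-3\}$;
\item[(b)] $B(x,R(x))\subset U$, and $|u(y)-u(x)|<\frac12$ for all $y\in B(x,R(x))$.
\end{enumerate}

\begin{thm}\label{splitting}
For every gauge $\tau\le R$ on $U$ there is a gauge $\sigma\le\tau$ such that, for every finite set $S\subset U$, there is a constant $C$ with this property. Let $\eps>0$, and let $e$ be a section over $A^-\cap A^+$ with
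\[
\|e\|_{x,\tau(x)}<\infty\ \text{ for all } x\in\Sigma,\qquad\|e\|_{S\cap\Sigma,\tau}\le\eps.
\]
Then there are sections $a$ over $\{u<1\}$ and $b$ over $\{u>-1\}$ such that
\begin{enumerate}
\item[(i)] $e=a+b$ on $\{|u|<1\}$;
\item[(ii)] $\|a\|_{x,\sigma(x)}<\infty$ if $u(x)\le0$, and $\|b\|_{x,\sigma(x)}<\infty$ if $u(x)\ge0$;
\item[(iii)] for $x\in S$, the norms in {\rm(ii)} are at most $C\eps$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $\tau_1=\kappa(\cdot,\tau)$, $\tau_2=\kappa(\cdot,\tau_1)$ and $\tau_3=\kappa(\cdot,\tau_2)$. Let $\mathcal E$ be the class of sections $e$ over $A^-\cap A^+$ with $\|e\|_{x,\tau(x)}<\infty$ for all $x\in\Sigma$. By (a) and (b), it contains the restrictions of the elements of $\mathcal G^-$ and $\mathcal G^+$.

\smallskip
\emph{Step 1: moving an error from $\Sigma^-$ to $\Sigma^+$.} We claim that for every finite set $T\subset U$ there is a constant $C_T$ such that, if $\delta>0$, $e\in\mathcal E$ and $\|e\|_{T\cap\Sigma^-,\tau_2}\le\delta$, then there is $a\in\mathcal G^-$ with
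\begin{equation}\label{move}
\|e-a\|_{T\cap\Sigma^+,\tau_2}\le\frac\delta2,\qquad
\|e-a\|_{T\cap\Sigma,\tau_3}\le C_T\delta,\qquad
\|a\|_{T\cap\{u<-2\},\tau_3}\le C_T\delta.
\end{equation}
For $x\in T\cap\{u\le2\}$, define
\[
f_x=\begin{cases}0&\text{if }u(x)<-2,\\ e&\text{if }x\in\Sigma,\end{cases}\qquad
r_x=\begin{cases}\tau(x)&\text{if }x\in\Sigma^+,\\ \tau_2(x)&\text{otherwise.}\end{cases}
\]
Suppose that $u(x)<-2$, that $x'\in\Sigma$, and that $B(x,r_x)$ meets $B(x',r_{x'})$. Then $x'\in\Sigma^-$ by (b). Hence $(f_x)$ is a $\delta$-patch. Property $(P)$ of $A^-$ gives a constant $C'$, depending only on $T$, and $g\in\mathcal G^-$ such that each of
\[
\|e-g\|_{T\cap\Sigma^+,\tau_1},\qquad\|e-g\|_{T\cap\Sigma,\tau_3},\qquad\|g\|_{T\cap\{u<-2\},\tau_3}
\]
is at most $C'\delta$. Now apply Lemma \ref{runge} in $A^-$ to $h=(e-g)/(C'\delta)$, with the sets $T\cap\Sigma^+\subset T\cap\{u\le2\}$, the radii $\tau_1(x)$ and $\eta=1/(2C')$. If $g'$ is the resulting section, then $a=g+C'\delta g'$ satisfies \eqref{move}.

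The symmetric claim, with $u$ replaced by $-u$ and the superscripts $\pm$ interchanged, holds as well. We let $C_T$ serve for both. Note that the new error on $\Sigma^+$ is measured in the same gauge $\tau_2$ as the old error on $\Sigma^-$, so the two claims can be alternated indefinitely.

\smallskip
\emph{Step 2: the iteration.} Choose a sequence $(y_j)$ in $U$, independent of $S$, such that the balls $B(y_j,\tau_3(y_j))$ cover $U$. Given $S$, put $S_k=S\cup\{y_1,\dots,y_k\}$ for $k\ge0$, and $C_k=\max\{C_T:T\subset S_{k+1}\}$. Choose integers $0=n_0<n_1<\cdots$ with $C_k4^{-n_k}\le2^{-k}$ for $k\ge1$. For $n_k\le n<n_{k+1}$ let $k(n)=k$ and $\theta_n=C_k4^{-n}$. Then $\sum_n\theta_n<\infty$.

Starting from $e_0=e$, we construct $a_n\in\mathcal G^-$, $b_n\in\mathcal G^+$ and $e_{n+1}=e_n-a_n-b_n\in\mathcal E$ so that
\begin{equation}\label{induction}
\|e_n\|_{S_{k(n)}\cap\Sigma^-,\tau_2}\le4^{-n}\eps.
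\end{equation}
This holds for $n=0$. Given $e_n$, apply Step 1 with $\delta=4^{-n}\eps$ and
\[
T=\bigl(S_{k(n)}\cap\{u<0\}\bigr)\cup\bigl(S_{k(n+1)}\cap\{u\ge0\}\bigr).
\]
We get $a_n$ with $\|e_n-a_n\|_{S_{k(n+1)}\cap\Sigma^+,\tau_2}\le\delta/2$. Next apply the symmetric claim to $e_n-a_n$, with the set $S_{k(n+1)}$. We get $b_n$ such that \eqref{induction} holds for $n+1$.

The other inequalities in \eqref{move} show that, for $x\in S_{k(n)}$ and in the norm $\|\cdot\|_{x,\tau_3(x)}$,
\begin{gather*}
\|a_n\|\le\theta_n\eps\ \text{ if }u(x)<-2,\qquad\|b_n\|\le\theta_n\eps\ \text{ if }u(x)>2,\\
\|e_n-a_n\|\le\theta_n\eps\ \text{ and }\ \|e_{n+1}\|\le\theta_n\eps\ \text{ if }x\in\Sigma.
\end{gather*}
For $x\in\Sigma$, write $a_n=e_n-(e_n-a_n)$ and $b_n=(e_n-a_n)-e_{n+1}$. Since $k(n)\to\infty$ and each single term below is finite, we conclude that for every $x\in\bigcup_kS_k$,
\begin{equation}\label{sums}
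\sum_n\|a_n\|_{x,\tau_3(x)}<\infty\ \text{ if }u(x)\le2,\qquad
\sum_n\|b_n\|_{x,\tau_3(x)}<\infty\ \text{ if }u(x)\ge-2,
\end{equation}
and $\|e_n\|_{x,\tau_3(x)}\to0$ if $x\in\Sigma$. For $x\in S=S_0$ the estimates hold for all $n$, so the sums in \eqref{sums} are at most $C\eps$, where $C=1+2\sum_n\theta_n$.

\smallskip
\emph{Step 3: the limit.} Define the gauge
\[
\sigma(x)=\min\Bigl\{\tau_3(x),\ \tfrac12\sup_j\bigl(\tau_3(y_j)-d(x,y_j)\bigr)\Bigr\},
\]
which does not depend on $S$. For every $x\in U$ there is $j$ with $\sigma(x)+d(x,y_j)\le\tau_3(y_j)$. For this $j$ we have $\|\cdot\|_{x,\sigma(x)}\le\|\cdot\|_{y_j,\tau_3(y_j)}$ and $|u(x)-u(y_j)|<\frac12$. By \eqref{sums} and (N.3), $a=\sum_na_n$ is a section over $\{u<1\}$, $b=\sum_nb_n$ is a section over $\{u>-1\}$, and (ii) and (iii) hold. Finally, $e_n\to0$ on $\{|u|<1\}$, which gives (i).
\end{proof}

\begin{lem}\label{union}
Let $A^-$ and $A^+$ have property $(P)$. Then:
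\begin{enumerate}
\item[(i)] every section over $A^-\cap A^+$ is the sum of a section over $A^-$ and a section over $A^+$;
\item[(ii)] $U=A^-\cup A^+$ has property $(P)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $e$ be such a section. By (N.2), and because $\Sigma$ is closed in $U$, there is a gauge $\tau\le R$ on $U$ with $\|e\|_{x,\tau(x)}<\infty$ for $x\in\Sigma$. Apply Theorem \ref{splitting} with $S=\emptyset$. Then extend $a$ to $A^-$ by $e-b$, and extend $b$ to $A^+$ by $e-a$.

(ii) Let $\sigma$ be the gauge given by Theorem \ref{splitting} for $\tau=\kappa(\cdot,R)$. Let $(f_x)_{x\in S}$ be an $\eps$-patch with radii $r_x$, and put $r'_x=\kappa(x,r_x)$ and $r''_x=\kappa(x,r'_x)$. The constants $C_1,C_2,C_3$ below depend only on $S$ and the radii. Property $(P)$ of $A^+$ gives $\beta\in\mathcal G^+$ with
\[
\|\beta-f_x\|_{x,r'_x}\le C_1\eps\qquad(x\in S,\ u(x)\ge-3).
\]
On $S\cap\{u\le2\}$ consider a new family: $f_x$ with radius $r'_x$ if $u(x)<-2$, and $\beta$ with radius $R(x)$ if $x\in\Sigma$. If a ball of the first kind meets one of the second kind, then its center satisfies $u(x)>-3$ by (b). So this family is a $C_1\eps$-patch, and property $(P)$ of $A^-$ gives $\alpha\in\mathcal G^-$ with
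\[
\|\alpha-f_x\|_{x,r''_x}\le C_2\eps\quad(x\in S,\ u(x)<-2),\qquad\|\alpha-\beta\|_{S\cap\Sigma,\tau}\le C_2\eps.
\]
Write $\alpha-\beta=a+b$ by Theorem \ref{splitting}. Define $g=\alpha-a$ on $\{u<1\}$ and $g=\beta+b$ on $\{u>-1\}$. Then $g\in\A_\sigma(U)$, and near $x\in S$ we have
\[
g-f_x=\begin{cases}(\alpha-f_x)-a&\text{if }u(x)<-2,\\
(\alpha-\beta)+(\beta-f_x)-a&\text{if }-2\le u(x)\le0,\\
(\beta-f_x)+b&\text{if }u(x)>0.\end{cases}
\]
In each case $\|g-f_x\|_{x,\min\{r''_x,\sigma(x)\}}\le C_3\eps$. Thus $U$ has $(P)$, with the gauge $\sigma$ and the shrinking function $\min\{\kappa(x,\kappa(x,r)),\sigma(x)\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Let $(c_{jk})$ be a $1$-cocycle of $\A^E$ for an open cover $(W_j)$ of $M$. Call an open set $U$ \emph{good} if it has property $(P)$ and the restriction of the cocycle to the cover $(W_j\cap U)$ is a coboundary. Open subsets and disjoint unions of good sets are good. By Lemma \ref{local}, every point has a good neighborhood.

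Suppose that $A^-$ and $A^+$ are good, with $c_{jk}=s^\pm_j-s^\pm_k$ over $A^\pm$. The differences $s_j^--s_j^+$ define one section over $A^-\cap A^+$, which we write as $a+b$ by Lemma \ref{union}(i). Then $s_j^--a$ and $s_j^++b$ agree on their common domain and split the cocycle over $A^-\cup A^+$. In view of Lemma \ref{union}(ii), finite unions of good sets are good.

Cover $M$ by good sets $G_1,G_2,\dots$, and take a locally finite continuous partition of unity $(\chi_n)$ with $\chi_n=0$ off $G_n$. Put $\nu=\sum_nn\chi_n$ and $V_k=\{k-1<\nu<k+1\}$ for $k\ge1$. Each $V_k$ is contained in $G_1\cup\dots\cup G_k$, so it is good. Since $V_k\cap V_l=\emptyset$ for $|k-l|\ge2$, the sets $\bigcup_{k\text{ odd}}V_k$ and $\bigcup_{k\text{ even}}V_k$ are good, and so is their union $M$. Hence $H^1(M,\A^E)=0$.

The same conclusion holds for every open subset $U$ of $M$. Embed $\A^E$ in a flabby sheaf $\mathcal F$, with quotient $\mathcal Q$. Since $H^1(U,\A^E)=0$, the map $\mathcal F(U)\to\mathcal Q(U)$ is onto for every $U$, so $\mathcal Q$ is flabby. Therefore $H^q(M,\A^E)\cong H^{q-1}(M,\mathcal Q)=0$ for $q\ge2$.
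\end{proof}

To construct the embedding, we prescribe singularities in all the charts at once.

\begin{lem}\label{principal}
Let $Z_i$ be Banach spaces and let $m_i:U_i\setminus F_i\to Z_i$ be analytic. There are open sets $U'_i$, with $F_i\subset U'_i\subset U_i$, and analytic maps $a_i:U'_i\to Z_i$ and $b_i:M\setminus F_i\to Z_i$ such that:
\begin{enumerate}
\item[(i)] $m_i+a_i=b_i$ on $U'_i\setminus F_i$;
\item[(ii)] for every $x\in M$, the maps $a_i$ with $x\in F_i$ and the maps $b_i$ with $x\notin F_i$ form an analytic map from a neighborhood of $x$ into $Z=(\bigoplus_iZ_i)_\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $W_x=\bigcap_{i:\,x\in F_i}U_i\setminus\bigcup_{i:\,x\notin F_i}F_i$ is an open neighborhood of $x$. Let $c_{xy}:W_x\cap W_y\to Z$ have $i$-th component $(\mathbf 1_{F_i}(x)-\mathbf 1_{F_i}(y))m_i$, understood to be $0$ when the coefficient vanishes. Only finitely many coefficients are non-zero, and for those $W_x\cap W_y\subset U_i\setminus F_i$. So $(c_{xy})$ is an analytic cocycle. By Theorem \ref{vanishing}, $c_{xy}=n^y-n^x$ with $n^x:W_x\to Z$ analytic. The components $n^x_i$ with $x\in F_i$ agree on the overlaps and define $a_i$ on $U'_i=\bigcup_{x\in F_i}W_x$. Those with $x\notin F_i$ define $b_i$ on $M\setminus F_i$.
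\end{proof}

The next lemma follows from Theorem \ref{vanishing} by the usual argument (compare \cite[\S12]{LP}).

\begin{lem}\label{retraction}
Let $N$ be a closed split analytic submanifold of a separable Banach space $Y$ with the BAP. Then $N$ is an analytic retract of an open neighborhood.
\end{lem}

\begin{proof}
Each component of $N$ is modelled on a complemented subspace of $Y$, so Theorem \ref{vanishing} applies to it. Locally on $N$ there are analytic families of projections $p_j(x)$ of $Y$ onto $T_xN$. Their differences form a cocycle in the bundle of operators $Y/T_xN\to T_xN$. Splitting it, we obtain a global analytic family of projections $p(x)$ onto $T_xN$.

The map $(x,v)\mapsto x+v$, from the bundle $\ker p$ to $Y$, is a local diffeomorphism along the zero section and maps that section homeomorphically onto $N$. Hence it is an analytic diffeomorphism of a neighborhood of the zero section onto a neighborhood of $N$ (see \cite[Ch.~IV, \S5]{Lang}). The bundle projection gives the retraction.
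\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding}]
Let $J=\{(i,\xi):\xi\in F_i\}$. For $j=(i,\xi)\in J$, define on $U_i$
\[
q_j=Q_{\psi_i(\xi)}\circ\psi_i,\qquad v_j=\psi_i-\psi_i(\xi).
\]
If $x\in U_i\setminus F_i$, then $\psi_i(x)$ has positive distance from the bounded set $\psi_i(F_i)$. By \eqref{Q1} and \eqref{Q2}, the map
\[
m_i=\bigl(\log q_{(i,\xi)},\ v_{(i,\xi)}/q_{(i,\xi)}\bigr)_{\xi\in F_i}:U_i\setminus F_i\to\ell_\infty(F_i,\R\times X)
\]
is therefore analytic. Apply Lemma \ref{principal}, and denote by $(\alpha_j,\alpha'_j)$ and $(\beta_j,\beta'_j)$ the components of $a_i$ and $b_i$. Put
\[
(h_j,g_j)=\begin{cases}\bigl(q_je^{\alpha_j},\ e^{\alpha_j}(v_j+q_j\alpha'_j)\bigr)&\text{on }U'_i,\\
\bigl(e^{\beta_j},\ e^{\beta_j}\beta'_j\bigr)&\text{on }M\setminus F_i.\end{cases}
\]
The two definitions agree by Lemma \ref{principal}(i). By (ii), the maps $h=(h_j):M\to\ell_\infty(J)$ and $(g_j):M\to\ell_\infty(J,X)$ are analytic.

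The map $h$ is a topological embedding. Indeed, suppose that $h(y_n)\to h(x)$, and let $j_n=(i(y_n),y_n)$. Since $h_{j_n}(y_n)=0$, we have $h_{j_n}(x)\to0$. By Lemma \ref{principal}(ii), the exponents at $x$ are bounded. Hence $x\in F_{i(y_n)}$ for all large $n$, and $q_{j_n}(x)\to0$. Only finitely many sets $F_i$ contain $x$, so \eqref{Q2} gives $y_n\to x$.

For $j=(i,\xi)$, the derivative $dg_j(\xi)=e^{\alpha_j(\xi)}d\psi_i(\xi)$ is invertible, so $g_j$ is a chart near $\xi$. Select a sequence $g^{(n)}$ among the maps $g_j$ such that $g^{(n)}$ is a chart on an open set $O_n$ and $\bigcup_nO_n=M$. Then $\gamma=(2^{-n}g^{(n)})_n$ is an analytic map from $M$ into $c_0(X)$.

Let $k$ be any analytic topological embedding of $M$ in a Banach space. Then $(\gamma,k)$ is an analytic diffeomorphism onto a split submanifold. Indeed, the image of $O_n$ is relatively open in the image of $M$, and it is the graph of an analytic map over an open subset of the $n$-th coordinate copy of $X$.

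It remains to make the image closed, for which we pass to a graph as in \cite[Proposition 5.5]{Patyi1}. The map $\Theta=(\gamma,h)$ takes its values in a separable Banach space $Y_0$. Its image is locally closed, so $\Delta=\overline{\Theta(M)}\setminus\Theta(M)$ is closed. If $\Delta=\emptyset$, take $k=h$. Otherwise, use the polynomials $Q_\xi$ of the space $Y_0$ to define
\[
h'=\bigl(1/(Q_\xi\circ\Theta)\bigr)_{\xi\in\Delta}:M\to\ell_\infty(\Delta),\qquad k=(h,h').
\]
The map $h'$ is analytic by \eqref{Q2}, and $\|h'(x)\|\ge\dist(\Theta(x),\Delta)^{-2}$ by \eqref{Q1}. In both cases $(\gamma,k)$ has closed image. The closed linear span of $k(M)$ is separable, so it is isometric to a subspace of $C[0,1]$ by the Banach--Mazur theorem. Regarding $k$ as a map into $C[0,1]$, we obtain the required embedding. The retraction is given by Lemma \ref{retraction}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{extension}]
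By Theorem \ref{embedding}, we may assume that $M$ is a separable Banach space $Y$ with the BAP. Let $r:O\to N$ be the retraction given by Lemma \ref{retraction}. The analytic function $s(y)=Q_0(y-r(y))$ vanishes on $N$ and is positive on $O\setminus N$. We apply Theorem \ref{vanishing} twice to the cover $\{O,Y\setminus N\}$.

First write $\log s=b-a$, with $a$ analytic on $O$ and $b$ analytic on $Y\setminus N$. Then $w=se^a=e^b$ is analytic on $Y$ and vanishes exactly on $N$. Next write $(f\circ r)/w=b'-a'$ in the same way. The map equal to $f\circ r+wa'$ on $O$ and to $wb'$ on $Y\setminus N$ is an analytic extension of $f$.
\end{proof}

For Corollary \ref{derham}, note that the usual homotopy formula proves the Poincar\'e lemma for analytic forms. Thus the sheaves of analytic forms give a resolution of the constant sheaf $\R$, and they are acyclic by Theorem \ref{vanishing}.

\section{Appendix. Embeddings in Hilbert space}

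The factor $C[0,1]$ in Theorem \ref{embedding} is there because the sublevel sets of $Q_\xi$ need not be bounded, so that we had to use all these polynomials together, in the supremum norm. When the square of the norm is a polynomial, this can be avoided. We obtain the statement mentioned in \cite[\S5]{PS}.

\begin{thm}
Every separable analytic manifold modelled on $X=\ell_2$ is analytically diffeomorphic to a closed analytic submanifold of $\ell_2$.
\end{thm}

\begin{proof}
For every $i$ choose open balls $B_{i,n}\subset X$, with centers $c_{i,n}$ and radii $\delta_{i,n}$, which form a base of the open set $\psi_i(\operatorname{int}F_i)$ and whose closures lie in it. On $U_i$ put $s_{i,n}=\|\psi_i-c_{i,n}\|^2-\delta_{i,n}^2$. If $x\in U_i\setminus F_i$ and $r=\dist(\psi_i(x),\psi_i(F_i))$, then $s_{i,n}(x)\ge r^2>0$ for all $n$. For fixed $i$ these quadratic polynomials are uniformly bounded and uniformly Lipschitz on bounded subsets of $X_\CC$. Hence $m_i=(\log s_{i,n})_n$ is an analytic map from $U_i\setminus F_i$ into $\ell_\infty$.

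Apply Lemma \ref{principal}, and put $h_{i,n}=s_{i,n}e^{a_{i,n}}$ on $U'_i$ and $h_{i,n}=e^{b_{i,n}}$ off $F_i$. These functions form an analytic map from $M$ into $\ell_\infty$, and the sets $\{h_{i,n}<0\}=\psi_i^{-1}(B_{i,n})$ form a base of $M$. Enumerate the functions as $(h_l)$. Then $k=(2^{-l}h_l)_l$ is an analytic topological embedding of $M$ in $\ell_2$.

The map $\gamma$ from the proof of Theorem \ref{embedding} is also analytic with values in $\ell_2(X)$. So $\Theta=(\gamma,k)$ embeds $M$ as a relatively closed analytic submanifold of an open subset $O$ of a separable Hilbert space $H$. If $O=H$, we are done. Otherwise we use the theorem of J. Kurzweil \cite{Kurzweil} that continuous functions on $O$ are uniform limits of analytic functions. It gives an analytic function $w\ge1/\dist(\cdot,H\setminus O)$ on $O$, and $(\Theta,w\circ\Theta)$ is a closed embedding of $M$ in $H\times\R$.
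\end{proof}

\end{document}
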